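\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\TT}{\mathbb T}
\newcommand{\bfD}{\mathbf D}\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}\newcommand{\cJ}{\mathcal J}\newcommand{\cF}{\mathcal F}
\newcommand{\sP}{\mathsf P}\newcommand{\sH}{\mathsf H}\newcommand{\sL}{\mathsf L}
\newcommand{\sK}{\mathsf K}\newcommand{\sT}{\mathsf T}\newcommand{\sfc}{\mathsf c}
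\newcommand{\sy}{\mathsf y}\newcommand{\sh}{\mathsf h}\newcommand{\sd}{\mathsf d}
\newcommand{\jx}{\langle x\rangle}\newcommand{\eps}{\epsilon}\newcommand{\nl}{\mathrm{nl}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\cof}{cof}

\title[Asymptotic stability of vortices]{Asymptotic stability of vortices for Manton's Chern-Simons-Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the self-dual $1$-vortex on $\R^2$ is asymptotically stable under Manton's Chern-Simons-Schr\"odinger flow, in the energy space and without symmetry. Every solution of degree one with nearly minimal energy converges locally in space, as $t\to\infty$ and up to gauge, to a single static vortex. The same holds for the radial $N$-vortex under $k$-fold symmetric perturbations whenever $k>N$. This answers, in the sense of local convergence, a question left open by Zhao \cite{Zhao}.

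The non-linearity is quadratic, and the linearised operator has threshold resonances. We show that radiation does not return to the vortex, using a quantitative convexity lemma for divergence-free stress tensors. We then show that a small solution which does not radiate is a vortex, using a virial estimate which is non-local in time and a Fermi golden rule whose constant can be computed exactly.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Manton \cite{Manton} proposed a dissipationless model for magnetic vortices in a thin superconductor. Its unknowns are a scalar field $\phi:\R\times\R^2\to\C$ and a real connection $1$-form $A$. Write $\bfD_\mu=\partial_\mu-iA_\mu$ and $F=dA$. At self-dual coupling the equations are
\begin{equation}\tag{CSS}\label{CSS}
\begin{split}
\bigl(i\bfD_t+\bfD^j\bfD_j+\tfrac12(1-|\phi|^2)\bigr)\phi&=0,\\
F_{tj}&=-\epsilon_{jk}\Im(\overline\phi\,\bfD^k\phi)-\partial_jF_{12},\\
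F_{12}&=\tfrac12(1-|\phi|^2).
\end{split}
\end{equation}
The last equation is Gauss's law. The system is invariant under the gauge transformations $(A,\phi)\mapsto(A+d\chi,e^{i\chi}\phi)$. With $\bfD_\pm=\bfD_1\pm i\bfD_2$ and $\psi=\bfD_+\phi$, the first two equations become
\begin{equation}\label{SD}
i\bfD_t\phi=-\bfD_-\psi,\qquad F_{t1}+iF_{t2}=\overline\phi\,\psi .
\end{equation}
Under Gauss's law, the Bogomol'nyi identity for the abelian Higgs energy reads
\[
\mathcal E[A,\phi]:=\tfrac12\int_{\R^2}|\bfD\phi|^2+F_{12}^2+\tfrac14(1-|\phi|^2)^2\,dx=\pi\deg[A,\phi]+\tfrac12\|\psi\|_{L^2}^2 .
\]
Configurations with $\psi=0$ are static solutions, the \emph{self-dual vortices}. They are determined up to gauge by the zeros of $\phi$ \cite{JT}. We denote the vortex of degree $N\ge1$ with all its zeros at the origin by
\[
\mathring A=\mathring A_\theta(r)\,d\theta,\qquad Q=U(r)e^{iN\theta}.
\]

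\subsection{The asymptotic stability problem}

Let $\mathfrak E$ be the set of $(A,\phi)\in H^1_{\rm loc}(\R^2)$ with finite energy and $A\in L^4\cap\dot H^1$ which satisfy Gauss's law. We use two results of Zhao.

\begin{theorem}[\cite{Zhao,ZhaoGF}]\label{thm:Z}\leavevmode
\begin{enumerate}
\item For data in $\mathfrak E$ with $\dv A=0$, there is a unique solution of \eqref{CSS} on $[0,\infty)$ with $A_t=\dv A$ for which $(A,\phi,\bfD\phi)$ is continuous into $(L^4\cap\dot H^1)\times(L^2+L^\infty)\times L^2$. It conserves the energy and the degree.
\item If $(A,\phi)\in\mathfrak E$ has degree $N$ and $\|\psi\|_{L^2}\ll_N1$, then some self-dual vortex lies within $O_N(\|\psi\|_{L^2})$ of it in $H^1\times L^2$.
\end{enumerate}
\end{theorem}

Each element of $\mathfrak E$ has a divergence-free representative in $\mathfrak E$, unique up to a constant phase, so it determines a solution up to gauge. Zhao deduced that self-dual vortices are orbitally stable, and recorded their asymptotic stability as an open problem, already for $N=1$ \cite[Section 1.2]{Zhao}.

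We call a configuration \emph{$k$-fold symmetric} if $A$ is invariant under rotation by $2\pi/k$ and $\phi(e^{2\pi i/k}z)=e^{2\pi iN/k}\phi(z)$, where $z=x^1+ix^2$. For $k=1$ this is no condition. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that either \textup{(I)} $N=k=1$, or \textup{(II)} $k>N\ge2$. Let $(A,\phi)$ solve \eqref{CSS} with $k$-fold symmetric data $(A^{\rm in},\phi^{\rm in})\in\mathfrak E$, and suppose that
\[
\eps:=\bigl\|(A^{\rm in},\phi^{\rm in})-(\mathring A,Q)\bigr\|_{H^1}\ll_{N,k}1 .
\]
Then there are a point $q_\infty=O(\eps)$, equal to zero in case \textup{(II)}, and gauge transformations $\chi(t)$ such that
\[
\mathsf u(t):=(A+d\chi,e^{i\chi}\phi)(t,\cdot+q_\infty)-(\mathring A,Q)
\]
has the following properties:
\begin{itemize}
\item \textup{(Stability).} $\sup_{t\ge0}\|\mathsf u(t)\|_{H^1}\lesssim\eps$.
\item \textup{(Convergence).} As $t\to\infty$, $\mathsf u(t)\to0$ weakly in $H^1$, hence strongly in $H^s_{\rm loc}$ for every $s<1$.
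\item \textup{(Local energy decay).} $\int_t^{t+1}\|\mathsf u(t')\|_{H^1(K)}^2\,dt'\to0$ as $t\to\infty$, for every ball $K$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
There is $\eps_0>0$ such that every solution of \eqref{CSS} with data in $\mathfrak E$, degree one and energy less than $\pi+\eps_0$ converges to a single self-dual vortex in the sense of Theorem \ref{thm:main}.
\end{corollary}

\begin{remark}
Strong convergence in $H^1(\R^2)$ is excluded by conservation of energy, unless the data is a vortex. Gauss's law cannot be dropped, since the first two equations of \eqref{CSS} conserve $F_{12}-\frac12(1-|\phi|^2)$ pointwise. The range $k>N$ is exactly the one in which $(\mathring A,Q)$ is the only $k$-fold symmetric self-dual $N$-vortex.
\end{remark}

\begin{remark}
We obtain no rate of decay and no description of the radiation at spatial infinity. Multi-vortices without symmetry are not covered, since we cannot prevent the vortices from drifting apart.
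\end{remark}

\subsection{Background and comparison to related models}

\subsubsection*{Vortices}
For the self-dual gradient flow, convergence to a vortex is due to Demoulini-Stuart \cite{DS} and Zhao \cite{ZhaoGF}. For Hamiltonian flows, the two closest results assume equivariance. Landoulsi-Shahshahani \cite{LS} proved asymptotic stability of the $N$-vortex for \eqref{CSS} on the hyperbolic plane, where Strichartz estimates are strong enough to control quadratic terms. L\"uhrmann-Palacios-Pusateri-Schlag-Shahshahani \cite{LPPSS} treated the $1$-vortex of the relativistic abelian Higgs model on $\R^2$. They take smooth, localised, equivariant data and obtain decay rates. Their linearised operator has an internal mode but no threshold resonance, and they verify the Fermi golden rule by rigorous numerics. For the Gross-Pitaevskii equation, orbital stability of the $1$-vortex was proved in \cite{GPS}.

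\subsubsection*{Asymptotic stability in the energy space}
The division of our proof into a monotonicity formula and a Liouville theorem follows Martel-Merle \cite{MM}. Radiation damping goes back to \cite{BP,SW}. Its combination with virial identities is due to Kowalczyk-Martel-Mu\~noz \cite{KMM}, and the functional in Section \ref{sec:FGR} is modelled on \cite{KM}. Palacios-Pusateri \cite{PP} used virial identities in the presence of a threshold resonance in one dimension. We work in Stuart's gauge \cite{Stuart}. The use of $\bfD_+$ to conjugate the linearised operator comes from \cite{KKO,LS}, and the threshold modes below are built from the zero modes of Aharonov-Casher \cite{AC}.

\subsection{Overview of the argument}

The perturbation $\xi$ solves a Schr\"odinger system with mass $1$ and quadratic derivative non-linearity. We do not prove dispersive estimates for it. We rely on the local conservation of momentum, $\partial_tp+\dv\TT=0$ away from the vortex, where $\TT$ is symmetric.

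\subsubsection*{Monotonicity}
A Morawetz weight such as $|x|$ has a degenerate Hessian, so the quadratic part of $\TT$ does not absorb the cubic part. However, after mollification, $\tr\TT$ is essentially non-negative, and $\TT$ itself is essentially non-negative away from the few places where $\xi$ concentrates. Time averages of $\TT$ are nearly divergence-free and so have an Airy stress function. By an Alexandrov-Bakelman-Pucci argument, this function is nearly convex. We obtain a monotonicity formula whose errors are summable over infinite time. As a result, weak limits of the solution at $t=\infty$ do not radiate.

\subsubsection*{Rigidity}
The virial identity for dilations degenerates on the threshold modes. The resulting cross term has a good sign at time frequencies above the threshold. Below the threshold we correct it using the ellipticity of the equation. This controls $\xi$ modulo threshold modes. The decaying threshold mode is then controlled through its second harmonic. By self-duality, the corresponding Fermi golden rule constant is a boundary term at the zero of $Q$.

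\subsection{Outline of the article}
Section \ref{sec:prelim} describes the linearised operator, and Section \ref{sec:eq} the equation for the perturbation. Sections \ref{sec:convex} and \ref{sec:mono} establish monotonicity. Sections \ref{sec:lin} and \ref{sec:rigid} establish rigidity. The main results are deduced in Section \ref{sec:end}. The gauge is constructed in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For a vector $V$ we write $V_\pm=V_1\pm iV_2$. We set $(f,g)=\int f\cdot\overline g\,dx$ and $\langle f,g\rangle=\Re(f,g)$. The letter $c$ denotes small positive constants. We fix a smooth cut-off $\beta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. A smooth function is \emph{localised} if it decays exponentially with all its derivatives. Put
\[
D=\nabla-i\mathring A,\qquad\rho=|Q|^2,\qquad\mathring F=\tfrac12(1-\rho).
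\]
We recall from \cite{JT} that $D_+Q=0$, that $Q/z^N$ is smooth and positive, and that $\mathring F>0$ has integral $2\pi N$. Moreover $\mathring F$, $DQ$ and $\mathring A_\theta-N$ are localised.

A perturbation $(\mathring A+a,Q+w)$ is recorded as the pair $\xi=(w,\alpha)$ with $\alpha=a_+$, and we write $\nabla\xi=(Dw,\nabla\alpha)$. A pair has \emph{weight} $m$ if $e^{-i(N+m)\theta}w$ and $e^{-i(1+m)\theta}\alpha$ are radial. It is $k$-fold symmetric if it contains only weights divisible by $k$. The pairs $\xi,\zeta$ below are always $k$-fold symmetric.

\subsection{The linearised operator}

Define
\begin{align*}
\cD\xi=(\cD_1\xi,\cD_2\xi)&=(D_+w-iQ\alpha,\ \partial_-\alpha+i\overline Qw),\\
\cD^*(f,g)&=(-D_-f-iQg,\ i\overline Qf-\partial_+g),
\end{align*}
and
\[
\cL=\cD^*\cD,\qquad\sP=D_+D_+^*,\qquad\sH=1+D_+^*D_+,\qquad\sL=-\Delta+\rho .
\]
The pair $Z=(\frac12D_-Q,i\mathring F)$ generates translations and has weight $-1$. We abbreviate $\sd(\zeta)=\|\cD_2\zeta\|_{L^2}+|(\zeta,Z)|$.

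\begin{lemma}\label{lem:lin}\leavevmode
\begin{enumerate}
\item $\sP=D_+^*D_++2\mathring F$ and $\cD\cD^*=\operatorname{diag}(\sH,\sL)$. Also $\cL=1-\nabla\cdot\nabla+\mathcal V$ with $\mathcal V$ a localised matrix.
\item $\sP$ has no eigenfunction in $H^{-1}$.
\item Among $k$-fold symmetric pairs of polynomial growth, $\ker\cD$ is $\C Z$ in case \textup{(I)} and trivial in case \textup{(II)}.
\item $\|\zeta\|_{H^1}\lesssim\|\cD\zeta\|_{L^2}+|(\zeta,Z)|$ and $\langle(\cL-1)\zeta,\zeta\rangle\ge-C\sd(\zeta)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is a computation using $D_+Q=0$, $[D_1,D_2]=-i\mathring F$ and $2\mathring F+\rho=1$. The same identities give $\cD Z=0$.

(2) An eigenfunction lies in $H^\infty$. Since $\sP\ge2\mathring F>0$, its eigenvalue is positive. Each of its angular components then solves an exponentially small perturbation of Bessel's equation at infinity, which has no non-zero $L^2$-solution.

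(3) By (1), elements of the kernel are localised. For one of weight $m$, the function $u=w/Q$ satisfies $\alpha=-i\partial_+u$ and $\sL u=0$ away from the origin. The decaying solution of this ODE is unique up to a constant. As $\sL>0$, it is singular at the origin, like $r^{-|m|}$, or like $\log r$ if $m=0$. Boundedness of $\alpha$ forces $m<0$, and boundedness of $w$ forces $m\ge-N$.

(4) We have $\sH\ge1$ and $\sL\ge c$. Thus $\zeta=\cD^*(\sH^{-1}\cD_1\zeta,\sL^{-1}\cD_2\zeta)$ modulo the kernel, which gives $\|\zeta\|_{L^2}^2\le\|\cD_1\zeta\|_{L^2}^2+C\sd(\zeta)^2$. Both claims follow.
\end{proof}

\section{The equation for the perturbation}\label{sec:eq}

We work in a frame centred at a moving point $q(t)$, and impose
\begin{equation}\label{constraint}
\cD_2\xi=-\tfrac i2|w|^2,\qquad(\xi,Z)=0 .
\end{equation}
The imaginary part of the first condition is Gauss's law, and its real part is Stuart's gauge. Write
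\[
v=\dot q,\qquad\psi=\cD_1\xi-i\alpha w,\qquad\sT_v=v\cdot\nabla\xi+v_+Z .
\]
Then \eqref{SD} becomes, for a real function $b$ which replaces $A_t$,
\begin{equation}\label{eq}
i\partial_t\xi=\cD^*(\psi,-ib)+(i\overline\alpha\psi-bw,\ i\overline w\psi)+i\sT_v .
\end{equation}
Equivalently, $i\partial_t\xi=\cL\xi+\cN$ with $\cN=\cN_0+i\sT_v$ and
\[
\cN_0=\cD^*\bigl(-i\alpha w,\ \tfrac i2|w|^2-ib\bigr)+(i\overline\alpha\psi-bw,\ i\overline w\psi).
\]

\begin{definition}
An \emph{$\eps$-perturbation} on an interval $I$ is a distributional solution $(\xi,b,q)$ of \eqref{constraint}-\eqref{eq} such that $\sup_I\|\xi\|_{H^1}\le\eps$, $b\in L^\infty_{\rm loc}(I;L^2)$, and $q$ is locally Lipschitz with $|q|\le1$. In case (II) we require $q=0$.
\end{definition}

\begin{proposition}\label{prop:gauge}
Under the hypotheses of Theorem \ref{thm:main}, there is a $C\eps$-perturbation on $[0,\infty)$ such that $(A,\phi)(t,\cdot+q(t))$ is gauge-equivalent to $(\mathring A+a,Q+w)(t)$. It satisfies $|q|\lesssim\eps$. In case \textup{(I)}, the quantity $\int p_+\,dx-i\pi q_+$ is conserved, where
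\[
p:=\tfrac12\Im(\overline\xi\cdot\nabla\xi)+\tfrac14\nabla^\perp|\alpha|^2,\qquad\nabla^\perp=(-\partial_2,\partial_1).
\]
\end{proposition}

The proof is in Appendix \ref{app}. Until Section \ref{sec:end} we consider an arbitrary $\eps$-perturbation with $\eps$ small.

\subsection{The non-local unknowns}

Apply $\Im\cD_2$ to \eqref{eq}, and separately pair \eqref{eq} with $Z$. By \eqref{constraint},
\begin{align}
\sL b&=\Re\partial_-(\overline w\psi)-\Im(\overline Q\overline\alpha\psi)-b\Re(\overline Qw)+\Im(w\,\overline{v\cdot DQ}),\label{b}\\
\|Z\|_{L^2}^2\,v_+&=-\bigl((\overline\alpha\psi+ibw,\ \overline w\psi)+v\cdot\nabla\xi,\ Z\bigr).\label{v}
\end{align}
Let $\sy(x)=\|\xi\|_{L^4(B(x,1))}$ and $\sh(x)=\|\nabla\xi\|_{L^2(B(x,1))}$. Both are $O(\eps)$.

\begin{lemma}\label{lem:b}
For almost every time and every $x$,
\[
\|b\|_{W^{1,4/3}(B(x,1))}+\|\cN_0\|_{L^{4/3}(B(x,1))}+e^{-c|x|}|v|\lesssim\int e^{-c|x-y|}\,\bigl(\sy^2+\sy\sh\bigr)(y)\,dy .
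\]
\end{lemma}

\begin{proof}
On $B(x,1)$, the $L^{4/3}$-norm of $|\xi|(|\xi|+|\nabla\xi|+|\xi|^2)$ is $O(\sy^2+\sy\sh)$. The operator $\sL^{-1}$ maps $W^{-1,4/3}$ to $W^{1,4/3}$ with exponential decay off the diagonal. The terms containing $b$ or $v$ on the right of \eqref{b}-\eqref{v} carry a factor $O(\eps)$, and are absorbed by a Neumann series.
\end{proof}

In particular $\partial_t\xi$ is bounded in $H^{-1}$, so by interpolation
\begin{equation}\label{holder}
\|\xi(t)-\xi(t')\|_{L^4}\lesssim\|\xi(t)-\xi(t')\|_{H^{1/2}}\lesssim|t-t'|^{1/4}.
\end{equation}

\subsection{The virial identity}

For a vector field $V$, bounded with all its derivatives, define the skew-adjoint operator
\[
\Lambda_V\xi=V\cdot\nabla\xi+\tfrac12(\dv V)\xi-\tfrac i2(\curl V)(0,\alpha).
\]
Then $\int V\cdot p\,dx=\frac12\langle\xi,-i\Lambda_V\xi\rangle$. Let $\nabla^sV$ be the symmetric part of $\nabla V$.

\begin{lemma}\label{lem:virial}
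We have $\frac d{dt}\int V\cdot p\,dx=\langle\cL\xi+\cN_0+i\sT_v,\Lambda_V\xi\rangle$, and
\begin{align}
\langle\cL\xi,\Lambda_V\xi\rangle&=\int\nabla^sV:\Re(\overline{\nabla\xi}\otimes\nabla\xi)+\nabla^2V\cdot S^{\rm lin}+V\cdot R^{\rm lin}\,dx,\label{V1}\\
\langle\cN_0,\Lambda_V\xi\rangle&=\int\nabla^sV:T^\nl+\nabla^2V\cdot S^\nl+V\cdot R^\nl\,dx,\label{V2}\\
\langle iv\cdot\nabla\xi,\Lambda_V\xi\rangle&=\int-(v\cdot\nabla V)\cdot p+\tfrac12(v\wedge V)\mathring F|w|^2\,dx.\label{V3}
\end{align}
The tensors are sums of monomials of the following types, up to complex conjugation of the factors:
\[
S^{\rm lin}:\ \xi\nabla\xi;\qquad R^{\rm lin}:\ \xi\nabla\xi,\ \xi^2;\qquad S^\nl,R^\nl:\ \xi^3,\ b\xi;\qquad
T^\nl:\ \xi^2\nabla\xi,\ \xi^2w,\ \xi^4,\ b\nabla\alpha,\ bw,\ bw^2 .
\]
The coefficients are independent of $t$ and bounded with all derivatives. Those of $R^{\rm lin}$ and $R^\nl$ are localised.
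\end{lemma}

\begin{proof}
By \eqref{constraint}, $\alpha$ is bounded in $H^{3/2}$. So $\cN$ is bounded in $L^2\times H^{-1/2}$ and $\Lambda_V\xi$ in $L^2\times H^{1/2}$. The first identity follows by mollifying in $x$, with the linear term understood as the right side of \eqref{V1}. The identities \eqref{V1} and \eqref{V3} are integrations by parts.

For \eqref{V2}, let $\mathsf G=\Im\cD_2\xi+\frac12|w|^2$, which vanishes by \eqref{constraint}. With $b$ frozen, $\cL\xi+\cN_0$ is the gradient of
\begin{equation}\label{ham}
\tfrac12\|\psi\|_{L^2}^2-\int b\,\mathsf G\,dx .
\end{equation}
Add $\frac12\|\cD_2\xi+\frac i2|w|^2\|_{L^2}^2$, whose gradient vanishes at $\xi$, and subtract $\frac12\|\cD\xi\|_{L^2}^2$. We find that $\cN_0$ is the gradient of $\int\mathsf k\,dx$, where
\[
\mathsf k=\Im(\overline{\cD_1\xi}\,\alpha w)+\tfrac12|\alpha w|^2+\tfrac12|w|^2\Im\cD_2\xi+\tfrac18|w|^4-b\,\mathsf G .
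\]
This is a polynomial in $Q,w,\alpha,D_+w,\partial_-\alpha,b$ and their conjugates. By density we may compute its variation for smooth fields. In the direction $\Lambda_V\xi$, with dots denoting bilinear expressions, we have
\begin{align*}
\delta w&=V^jD_jw+\nabla^sV\cdot w,\\
\delta\alpha&=V^j\partial_j\alpha-\tfrac i2(\curl V)\alpha+\nabla^sV\cdot\alpha,\\
\delta D_+w&=V^jD_jD_+w-\tfrac i2(\curl V)D_+w+\nabla^sV\cdot Dw+\nabla^2V\cdot w-V_+\mathring Fw,\\
\delta\partial_-\alpha&=V^j\partial_j\partial_-\alpha+\nabla^sV\cdot\nabla\alpha+\nabla^2V\cdot\alpha .
\end{align*}
Now $\mathsf k$ is invariant under a common phase rotation of $(\alpha,D_+w)$, so the terms with $\curl V$ cancel. It is also invariant under a common phase rotation of $(Q,w,D_+w)$. Hence the transport terms add up to $V\cdot\nabla\mathsf k+\mathsf G\,V\cdot\nabla b$, plus terms containing $V\cdot DQ$. Integrating by parts and using $\mathsf G=0$ gives \eqref{V2}.
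\end{proof}

The \emph{laboratory frame} is obtained by replacing each function $f(t,x)$ with $f(t,x-q(t))$. Since $|q|\le1$, Lemma \ref{lem:b} holds in both frames. Put $\mathfrak e=|\xi|^2+|\nabla\xi|^2$.

\begin{corollary}\label{cor:law}
In the laboratory frame,
\begin{equation}\label{law}
\partial_tp+\dv\TT=\cF,\qquad\TT=\Re(\overline{\nabla\xi}\otimes\nabla\xi)+T^\nl+\dv S .
\end{equation}
Here $\TT$ is symmetric, $|S|\lesssim|\xi|(|\nabla\xi|+|\xi|^2+|b|)$, and $\int e^{c|x|}|\cF|\,dx\lesssim1$.

Suppose that $\omega>0$ satisfies $\omega(x)\lesssim e^{c|x-y|/2}\omega(y)$ and $|\nabla\omega|\lesssim\omega/\ell(x)$, with $\ell\ge1$. Then, for $\eps\ll\delta\le1$,
\begin{align}
\int\omega|T^\nl|&\lesssim\Bigl(\int\omega\mathfrak e\Bigr)^{1/2}\Bigl(\int\omega\,\sy^2(\sy+\sh)^2\Bigr)^{1/2},\label{W1}\\
\int\omega\bigl(|T^\nl|+\ell^{-1}|S|+\ell^{-1}|p|\bigr)&\le\delta\int\omega|\nabla\xi|^2+\frac C\delta\int\omega\ell^{-2}|\xi|^2+C\omega(0).\label{W2}
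\end{align}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:virial} to $V(x+q(t))$. Its time derivative cancels the first term of \eqref{V3}. Second derivatives of $V$ are combinations of first derivatives of $\nabla^sV$, so $\TT$ can be taken symmetric. This gives \eqref{law}.

By Lemma \ref{lem:b},
\[
\int\omega(|\xi|^4+b^2)\lesssim\int\omega\,\sy^2(\sy+\sh)^2\lesssim\int\omega|\xi|^4+\eps^2\int\omega|\nabla\xi|^2 .
\]
The embedding $\dot W^{1,1}\subset L^2$, applied to $\omega^{1/2}|\xi|^2$, gives $\int\omega|\xi|^4\lesssim\eps^2\int\omega(|\nabla\xi|^2+\ell^{-2}|\xi|^2)$. Finally,
\[
|T^\nl|\lesssim(|\xi|^2+|b|)(|\nabla\xi|+|w|+|\xi|^2),
\]
and \eqref{constraint} gives $|w|\lesssim|\nabla\xi|+|\xi|^2$ for $|x|\ge2$. Both estimates follow from Cauchy-Schwarz.
\end{proof}

\section{A convexity lemma for stress tensors}\label{sec:convex}

The next lemma says that a divergence-free tensor with non-negative trace cannot hide a negative average in a small set. It is related to the vanishing mass conjecture \cite{Bou,GR}, but we need a polynomial rate. The last step of the proof is the contact set argument of Alexandrov-Bakelman-Pucci and Jensen \cite{Jensen}. Fix a radial $\varphi\in C_c^\infty(B_{1/4})$ with $\varphi\ge0$ and $\int\varphi=1$.

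\begin{lemma}\label{lem:convex}
Let $\eta\ll1$, and let $T$ be a smooth symmetric matrix field on $B_2\subset\R^2$ with
\[
\|T\|_{L^1}\le1,\qquad\|\dv T\|_{L^1}+\|(\tr T)_-\|_{L^1}\le\eta^{120},\qquad\bigl|\{\lambda_{\min}(T)<-\eta^{60}\}\bigr|\le\eta^{60}.
\]
Then $\int\varphi T\,dx\ge-2\eta I$.
\end{lemma}

\begin{proof}
\emph{Step 1: the stress function.} On symmetric traceless matrices, $\dv$ is a Cauchy-Riemann operator. So there is a smooth symmetric traceless $T'$ with $\dv T'=\dv T$ on $B_1$ and $\|T'\|_{L^1(B_1)}\lesssim\eta^{120}$. Then $T-T'=\cof\nabla^2\Phi_0$ on $B_1$, and we may normalise $\|\Phi_0\|_{W^{2,1}}\lesssim1$.

Let $\Phi_1$ be the Newtonian potential of $\beta(|x|)(\tr T)_-$. It is $C^2$ on $B_1$. By the weak type Calder\'on-Zygmund inequality,
\[
\|\Phi_1\|_{W^{1,1}(B_1)}+\|\nabla^2\Phi_1\|_{L^{1,\infty}}\lesssim\eta^{120}.
\]
Thus $\Phi=\Phi_0+\Phi_1$ is subharmonic on $B_1$, with $\|\Phi\|_{L^2}+\|\nabla\Phi\|_{L^1}\lesssim1$ and
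\begin{equation}\label{small}
\bigl|\{\lambda_{\min}(\nabla^2\Phi)<-3\eta^{60}\}\bigr|\lesssim\eta^{60}.
\end{equation}
Also $\int\varphi T=\cof\int\varphi\nabla^2\Phi+O(\eta^{120})$. Suppose that the lemma fails. After a rotation, $\int\varphi\,\partial_1^2\Phi\le-\eta$.

\emph{Step 2: three good points.} Put $\Delta_1\Phi(x)=\Phi(x+\eta e_1)+\Phi(x-\eta e_1)-2\Phi(x)$. Moving the difference onto $\varphi$ gives $\int\varphi\,\Delta_1\Phi\le-\eta^3+O(\eta^4)$. By Cauchy-Schwarz, the set of $x\in B_{1/4}$ with $\Delta_1\Phi(x)\le-\eta^3/4$ has measure $\gtrsim\eta^6$.

Let $s=\eta^{10}$ and $o(x)=\sup_{B(x,s)}\Phi-\Phi(x)$. By subharmonicity, $\Phi\le C$ on $B_{1/2}$, and $o(x)$ is at most four times the mean of $|\Phi-\Phi(x)|$ on $B(x,2s)$. So $\int_{B_{1/2}}o\lesssim s$. By Chebyshev's inequality there is a point, which we translate to the origin, with
\[
\Delta_1\Phi(0)\le-\eta^3/4,\qquad o(\pm\eta e_1)\lesssim\eta^4,\qquad|\Phi(\pm\eta e_1)|\lesssim\eta^{-6}.
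\]

\emph{Step 3: the contact set.} Let $l(x_1)$ be the affine function equal to $\Phi$ at $\pm\eta e_1$. On the rectangle $|x_1|\le\eta$, $|x_2|\le s$, consider
\[
\Psi=\Phi-l-\tfrac\eta{16}(\eta^2-x_1^2)-\eta^{-27}x_2^2 .
\]
Then $\Psi(0)\ge\eta^3/16$, while $\Psi\le C\eta^4$ on the boundary. Hence $\Psi-y\cdot x$ has an interior maximum whenever $|y|\le c\eta^2$. That is, $\nabla\Psi$ maps the set $\Gamma=\{\nabla^2\Psi\le0\}$ onto a set of area $\gtrsim\eta^4$. Since $\Delta\Psi\ge-2\eta^{-27}$, we have $|\det\nabla^2\Psi|\le\eta^{-54}$ on $\Gamma$. The area formula gives $|\Gamma|\gtrsim\eta^{58}$. But $\partial_1^2\Phi\le-\eta/8$ on $\Gamma$, which contradicts \eqref{small}.
\end{proof}

\section{Monotonicity of the outgoing momentum}\label{sec:mono}

In this section we take an $\eps$-perturbation on $[0,\infty)$ and work in the laboratory frame. Put $\gamma=10^{-4}$. A smooth convex function $\Theta$ is \emph{admissible} if $\nabla\Theta$ vanishes for $|x|\le\frac14$ and is homogeneous of degree zero for $|x|\ge8$. Fix a radial admissible $\Theta_0$ with $\nabla\Theta_0=x/|x|$ for $|x|\ge8$ and $\nabla^2\Theta_0>0$ for $\frac12\le|x|\le4$. Define
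\[
M^\Theta_R(t)=\int(\nabla\Theta)(x/R)\cdot p(t,x)\,dx .
\]
This is bounded uniformly in $R$ and $t$. Constants may depend on $\Theta$.

\begin{proposition}\label{prop:mono}
For admissible $\Theta$, $R\ge1$ and $0\le t_1\le t_2$,
\begin{equation}\label{mono}
M^\Theta_R(t_2)-M^\Theta_R(t_1)\ge\frac{c_\Theta}R\int_{t_1}^{t_2}\!\!\int_{R<|x|<2R}|\nabla\xi|^2-CR^{-4\gamma}\Bigl(1+\frac{t_2-t_1}R\Bigr),
\end{equation}
where $c_\Theta\ge0$ and $c_{\Theta_0}>0$.
\end{proposition}

\begin{proof}
We may assume that $R$ is large. Put $\kappa=R^{-1/16}$, $\ell=\kappa^{-14}$ and $\sigma=\kappa^{-15}$. Let $f^\sharp$ be the convolution of $f$ with $\beta(2t/\sigma)e^{-\langle\kappa x\rangle}$, normalised to have mass one. Fix $t\ge\sigma$ and set
\[
\mu(x)=\frac{\kappa^2}\sigma\int_{|t'-t|\le\sigma}\int e^{-\kappa|x-y|/2}\,\mathfrak e(t',y)\,dy\,dt'+\sigma e^{-\kappa|x|}.
\]
Note that $\int_{|x|\ge R/8}\mu\lesssim1$. We apply Corollary \ref{cor:law} with the weights $\kappa^2e^{-\langle\kappa(x-\cdot)\rangle}$, whose length scale is $\kappa^{-1}$. This gives
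\begin{equation}\label{T1}
|\TT^\sharp|+\sigma|\dv\TT^\sharp|\lesssim\mu,\qquad\tr\TT^\sharp\ge\tfrac12(|\nabla\xi|^2)^\sharp-C\kappa\mu .
\end{equation}
We claim also that
\begin{equation}\label{T2}
\TT^\sharp\ge-C\kappa\mu I\quad\text{outside a set of area }O(\kappa\ell^2).
\end{equation}
Call $y$ bad if $\sy(t',y)\ge\kappa$ for some $|t'-t|\le\sigma$. At one time, the set $\{\sy\ge\kappa/2\}$ is covered by $O(\kappa^{-4})$ unit balls. By \eqref{holder} it is enough to consider a grid of times with spacing $c\kappa^4$. So the bad points are covered by $O(\kappa^{-8}\sigma)$ unit balls, and their $\kappa^{-2}$-neighbourhood has area $O(\kappa^{-12}\sigma)=O(\kappa\ell^2)$. For $x$ outside this neighbourhood and all $y$,
\[
e^{-\kappa|x-y|}\sy(t',y)^2\lesssim\kappa^2e^{-\kappa|x-y|/2}.
\]
Then \eqref{W1} gives $|T^\nl|^\sharp(x)\lesssim\kappa\mu(x)$. Also $|(\dv S)^\sharp|\lesssim\kappa\mu$, and the first term of $\TT$ is non-negative. This proves \eqref{T2}.

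Let $\overline\mu(x)$ be the mean of $\mu$ on $B(x,2\ell)$. By \eqref{T1}, \eqref{T2} and Chebyshev's inequality, the tensor $y\mapsto c\,\TT^\sharp(x+\ell y)/\overline\mu(x)$ satisfies the hypotheses of Lemma \ref{lem:convex} with $\eta=C\kappa^{1/120}$. With $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$, we conclude that
\begin{equation}\label{T3}
\TT^\sharp*\varphi_\ell\ge-CR^{-4\gamma}\,\overline\mu\,I\quad\text{everywhere}.
\end{equation}

Let $M^\sharp(t)=\int(\nabla\Theta)(x/R)\cdot(p^\sharp*\varphi_\ell)\,dx$. By \eqref{law},
\[
\frac d{dt}M^\sharp=\frac1R\int(\nabla^2\Theta)(x/R):(\TT^\sharp*\varphi_\ell)\,dx+O(e^{-c\kappa R}).
\]
By \eqref{T3} this is at least $-CR^{-1-4\gamma}$. For $\Theta_0$, write $\nabla^2\Theta_0$ as $c\mathbf 1_{1/2\le|x|\le4}I$ plus a non-negative matrix, and use the trace bound in \eqref{T1} on the first part. This produces the positive term.

Finally $|\frac d{dt}M_R^\Theta|\lesssim R^{-1}$ by \eqref{law}. So $M^\sharp-M^\Theta_R=O(\sigma/R)=O(\kappa)$, and moving $t_1,t_2$ by $O(\sigma)$ changes both sides of \eqref{mono} by $O(\kappa)$. Integrating in time completes the proof.
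\end{proof}

The error in \eqref{mono} is small for times slightly longer than $R$. We can therefore reach infinite time by changing the scale.

\begin{corollary}\label{cor:mono}
For each admissible $\Theta$ there is a number $M^\Theta_\infty$ such that, for dyadic $R\ge1$,
\begin{equation}\label{Mlimit}
\limsup_{t\to\infty}|M^\Theta_R(t)-M^\Theta_\infty|\lesssim R^{-\gamma}.
\end{equation}
Moreover,
\begin{equation}\label{flux}
\limsup_{t\to\infty}\int_t^{t+R}\!\!\int_{R<|x|<2R}|\nabla\xi|^2\lesssim R^{1-\gamma}.
\end{equation}
\end{corollary}

\begin{proof}
Put $T_R=R^{1+2\gamma}$ and drop the superscript $\Theta$. Apply \eqref{mono} to $\Theta_0$ at scales comparable to $R$. It shows that every interval of length $T_R$ contains a time at which $\int_{R/4<|x|<16R}|\nabla\xi|^2\lesssim R^{-2\gamma}$. At that time $|M_R-M_{2R}|\lesssim R^{-\gamma}$. Using \eqref{mono} before and after it, we obtain for $T_R\le t'-t\le3T_R$
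\[
M_{2R}(t')\ge M_R(t)-CR^{-\gamma},\qquad M_R(t')\ge M_{2R}(t)-CR^{-\gamma}.
\]
Let $R_1,R_2$ be dyadic and let $t_2-t_1$ be large. Starting from $(R_1,t_1)$, double the scale repeatedly up to a scale $R_*$, then halve it repeatedly down to $R_2$. Each step between $R$ and $2R$ takes time $T_R$. Choose $R_*$ maximal subject to the total time being at most $t_2-t_1$. The remaining time is at most $2T_{R_*}$, and we spend it at scale $R_*$. Summing the geometric series of errors,
\[
M_{R_2}(t_2)\ge M_{R_1}(t_1)-C(R_1^{-\gamma}+R_2^{-\gamma}).
\]
Hence $\liminf M_{R_2}\ge\limsup M_{R_1}-C(R_1^{-\gamma}+R_2^{-\gamma})$ for all $R_1,R_2$, which implies \eqref{Mlimit}. Inserting \eqref{Mlimit} into \eqref{mono} for $\Theta_0$ gives \eqref{flux}.
\end{proof}

\section{The linear virial estimate}\label{sec:lin}

\subsection{Threshold modes}

For $0\le j\le N$, the function $e_j=Qz^{-j}$ is smooth and $D_+e_j=0$. By Lemma \ref{lem:lin}, the pair
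\[
E_j=\cD^*(e_j,0)=(-D_-e_j,\ i\rho z^{-j})
\]
satisfies $\cD E_j=(e_j,0)$, $\cL E_j=E_j$ and $(E_j,Z)=0$. It has weight $-j-1$, and $|\nabla E_j|+|D_-e_j|\lesssim\jx^{-2}$. The $k$-fold symmetric modes are indexed by
\[
\cJ=\{0,1\}\ \text{ in case (I)},\qquad\cJ=\{N\}\ \text{ if }k=N+1,\qquad\cJ=\emptyset\ \text{ if }k>N+1 .
\]
For $\sfc\in\C^\cJ$ write $\sfc\cdot E=\sum\sfc_jE_j$. For $\zeta=(w,\alpha)$ define
\[
\|\zeta\|_\cX^2=\int|\nabla\zeta|^2+|w|^2+\jx^{-4}|\zeta|^2\,dx,\qquad[\zeta]=\min_{\sfc}\|\zeta-\sfc\cdot E\|_\cX .
\]
By Hardy's inequality, $\|\jx^{-3/2}\zeta\|_{L^2}\lesssim\|\zeta\|_\cX$. So $\zeta\mapsto\jx^{-2}\zeta$ is compact from $\cX$ to $L^2$. If $\sfc(\zeta)$ is any family of bounded functionals on $\cX$ dual to the $E_j$, then $[\zeta]\sim\|\zeta-\sfc(\zeta)\cdot E\|_\cX$.

Put $h_j=(x\cdot\nabla+j)E_j$. Its first component is $O(\jx^{-2})$ and its second is localised, so $(\cdot,h_j)$ is bounded on $\cX$. By comparing weights, $(E_i,h_j)=s_j\delta_{ij}$. Each component of $E_j$ has constant phase along rays, so $s_j=\int(\frac12x\cdot\nabla+j)|E_j|^2\,dx$. Integrating by parts,
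\begin{equation}\label{sj}
s_0=\int1-|E_0|^2\,dx=4\pi N,\qquad s_1=\pi,\qquad s_j=(j-1)\|E_j\|_{L^2}^2\quad(j\ge2).
\end{equation}
For $s_0$ we used $\int|D_-Q|^2=(\sP Q,Q)=\int\rho(1-\rho)$. What matters below is that every $s_j$ is positive.

\subsection{Coercivity}

Let
\[
\cQ(\zeta)=\tfrac12\langle[\cL,x\cdot\nabla]\zeta,\zeta\rangle .
\]
This is the form \eqref{V1} with $V=x$. It equals $\|\nabla\zeta\|_{L^2}^2$ plus lower-order terms with localised coefficients, and so it extends to $\cX$.

\begin{proposition}\label{prop:lin}
Let $\tau\in\R$, $\zeta\in H^1$ and $n=(\cL-\tau)\zeta$. The following hold uniformly in $\tau$:
\begin{itemize}
\item \textup{(Away from the threshold).} If $|\tau-1|\ge\frac1{10}$, then
\begin{equation}\label{away}
\|\zeta\|_{H^1}\lesssim[\zeta]+\|n\|_{H^{-1}}.
\end{equation}
\item \textup{(Corrected virial estimate).} There is a constant $C_0$ such that
\begin{equation}\label{coercive}
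c[\zeta]^2\le\cQ(\zeta)+\langle n,\sK_\tau\zeta\rangle+C\|n\|_{H^{-1}}^2+C\sd(\zeta)^2,
\end{equation}
where
\[
\sK_\tau\zeta=C_0\mathbf 1_{\frac9{10}<\tau<1}\,\zeta-\mathbf 1_{|\tau-1|<\frac1{10}}\sum_{j\in\cJ}s_j^{-1}(\zeta,h_j)h_j .
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of \eqref{away}]
In both proofs put $\sfc_j=s_j^{-1}(\zeta,h_j)$ and $\tilde\zeta=(\tilde w,\tilde\alpha)=\zeta-\sfc\cdot E$. Then
\begin{equation}\label{shift}
(\tau-1)\zeta=(\cL-1)\tilde\zeta-n .
\end{equation}
So $\|\zeta\|_{H^{-1}}\lesssim[\zeta]+\|n\|_{H^{-1}}$. Since $|\sfc|\lesssim\|\zeta\|_{H^{-1}}$ and $\|\nabla\zeta\|_{L^2}\lesssim[\zeta]+|\sfc|$, the claim follows.
\end{proof}

\begin{proof}[Proof of \eqref{coercive}]
\emph{Step 1: local terms.} We claim that for each $\delta>0$,
\begin{equation}\label{compact}
\|\jx^{-2}\tilde\zeta\|_{L^2}\le\delta[\zeta]+C_\delta\bigl(\|n\|_{H^{-1}}+\sd(\zeta)\bigr).
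\end{equation}
Otherwise there are $\tau_m,\zeta_m$ for which the left side equals $1$, $\tilde\zeta_m$ is bounded in $\cX$, and $n_m$ and $\sd(\zeta_m)$ tend to zero. Let $\tilde\zeta\ne0$ be a weak limit of $\tilde\zeta_m$. The functions
\[
g_m=D_+\cD_1\zeta_m=D_+^2\tilde w_m-iQ\partial_+\tilde\alpha_m
\]
are bounded in $H^{-1}$. They satisfy $(\sP+1-\tau_m)g_m=D_+\cD_1n_m\to0$ in $H^{-3}$. Their weak limit vanishes: this is clear if $|\tau_m|\to\infty$, and follows from Lemma \ref{lem:lin}(2) otherwise.

Thus $f=\cD_1\tilde\zeta$ solves $D_+f=0$, so $f/e_N$ is entire. As $\jx^{-3/2}f\in L^2$, we get $f=\sum\sfc'_je_j$, with $j\in\cJ$ by symmetry. Then $\tilde\zeta-\sfc'\cdot E$ lies in $\ker\cD$ and is orthogonal to $Z$, so it vanishes. Since $(\tilde\zeta,h_j)=0$, we get $\tilde\zeta=0$, a contradiction.

Next, $i\overline Q\tilde w=\cD_2\zeta-\partial_-\tilde\alpha$ controls $\|\tilde w\|_{L^2}$ up to local terms. With \eqref{compact} this gives
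\begin{equation}\label{Qtilde}
\cQ(\tilde\zeta)\ge\tfrac12\|\nabla\tilde\zeta\|_{L^2}^2-C\|\jx^{-2}\tilde\zeta\|_{L^2}^2\ge c[\zeta]^2-C\|n\|_{H^{-1}}^2-C\sd(\zeta)^2 .
\end{equation}

\emph{Step 2: the cross term.} We have $[\cL,x\cdot\nabla]E_j=(\cL-1)h_j$. This pair is localised, because $\nabla\cdot\nabla E_j=\mathcal VE_j$ is. Integration by parts shows that it is orthogonal to every $E_i$. Expanding $\cQ$, we obtain $\cQ(\zeta)=\cQ(\tilde\zeta)+\mathcal C$, where
\[
\mathcal C=\langle\tilde\zeta,(\cL-1)\,\sfc\cdot h\rangle=\langle(\cL-1)\zeta,\sfc\cdot h\rangle=(\tau-1)\sum s_j|\sfc_j|^2+\langle n,\sfc\cdot h\rangle .
\]
There are three cases.
\begin{itemize}
\item If $|\tau-1|\ge\frac1{10}$, pair \eqref{shift} with $h_j$. This gives $|\sfc|\lesssim\|\jx^{-2}\tilde\zeta\|_{L^2}+\|n\|_{H^{-1}}$. So $|\mathcal C|$ is bounded by the square of this quantity, and is absorbed using \eqref{compact}.
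\item If $1\le\tau<\frac{11}{10}$, then $\mathcal C+\langle n,\sK_\tau\zeta\rangle\ge0$ by \eqref{sj}.
\item If $\frac9{10}<\tau<1$, then $\langle n,\zeta\rangle\ge(1-\tau)\|\zeta\|_{L^2}^2-C\sd(\zeta)^2$ by Lemma \ref{lem:lin}(4). Choose $C_0$ so that $\sum s_j|\sfc_j|^2\le C_0\|\zeta\|_{L^2}^2$. Then $\mathcal C+\langle n,\sK_\tau\zeta\rangle\ge-C\sd(\zeta)^2$.
\end{itemize}
Together with \eqref{Qtilde}, this proves \eqref{coercive}.
\end{proof}

\section{Rigidity of non-radiating solutions}\label{sec:rigid}

\begin{theorem}\label{thm:rigid}
Let $\eps\ll1$, and let $(\xi,b,q)$ be an $\eps$-perturbation on $\R$. Suppose that in the laboratory frame, for all dyadic $R\ge1$,
\begin{equation}\tag{NR}\label{NR}
\sup_{t\in\R}\int_t^{t+R}\!\!\int_{R<|x|<2R}|\nabla\xi|^2\lesssim R^{1-\gamma}.
\end{equation}
Then $\xi\equiv0$.
\end{theorem}

We measure $\xi$ in the moving frame on the parabolic cylinders $\cB_R=(-R^2,R^2)\times B_R$. Let $\varkappa_j$ be the multiple of $\beta(2|x|)E_j$ with $(E_j,\varkappa_j)=1$. For $j\in\cJ$ put $\sfc_j(t)=(\xi(t),\varkappa_j)$, and put $\sfc_j=0$ otherwise. Write $\tilde\xi=(\tilde w,\tilde\alpha)=\xi-\sfc\cdot E$, and define
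\begin{align*}
X(R)^2&=\int_{\cB_R}|\nabla\tilde\xi|^2+|\tilde w|^2+\jx^{-4}|\tilde\xi|^2,&Y(R)^4&=\int_{\cB_R}|\xi|^4,\\
W(R)^2&=\frac1{R^2}\int_{\cB_R}\bigl(|\xi|^2+\jx^2|\nabla\xi|^2\bigr)+\frac1R,&\nu(R)^2&=X(R)+Y(R)^2+W(R).
\end{align*}

\begin{proposition}\label{prop:three}
Assume the hypotheses of Theorem \ref{thm:rigid}, and let $R$ be large. Write $X,Y,W,\nu$ for the values at $8R$. Then the following hold:
\begin{itemize}
\item \textup{(Exterior bound).}
\begin{equation}\label{ext}
W(R)\lesssim1 .
\end{equation}
\item \textup{(Virial bound).}
\begin{equation}\label{vir}
X(R)^2\lesssim Y^2\nu^2+\eps\nu^4+YW+W^2 .
\end{equation}
\item \textup{(Fermi golden rule).} Given $\delta>0$, if $\eps$ and $R^{-1}$ are small depending on $\delta$, then
\begin{equation}\label{FGR}
Y(R)\le\delta\nu .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
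Let $G(R)=X(R)^2+Y(R)^4$. Apply \eqref{FGR} at scale $8R$ and insert it into \eqref{vir}. By Young's inequality and \eqref{ext}, for small $\delta$ and $\eps$,
\begin{equation}\label{iterate}
G(R)\le64^{-3}G(64R)+CW(64R)^{4/3}.
\end{equation}
Trivially $G(R)\lesssim R^2$. Iterating \eqref{iterate} and using \eqref{ext}, we find $G(\infty)<\infty$.

We now check that $W(R)\to0$. Since $\xi\in L^4(\R^{1+2})$ and $|\cB_R|\sim R^4$, we have $R^{-2}\int_{\cB_R}|\xi|^2\to0$. Since $\nabla\tilde\xi\in L^2(\R^{1+2})$, dominated convergence gives $R^{-2}\int_{\cB_R}\jx^2|\nabla\tilde\xi|^2\to0$. Finally,
\[
R^{-2}\int_{\cB_R}\jx^2|\sfc\cdot\nabla E|^2\lesssim R^{-1}\log R\,\|\sfc\|_{L^4(\R)}^2\to0 .
\]
Letting $R\to\infty$ in \eqref{iterate} gives $G(\infty)=0$.
\end{proof}

\subsection{The exterior bound}

\begin{proof}[Proof of \eqref{ext}]
As $|q|\le1$, it suffices to show that $\int_{\cB_R}\jx^2|\nabla\xi|^2\lesssim R^2$ in the laboratory frame. Let $\delta=\gamma/4$, $R'\gg R^2$ and $\varrho=(R^4+t^2+|x|^4)^{1/4}$. We test \eqref{law} against
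\[
V=\beta(t/R')\,\langle x/R'\rangle^{-2}\,V_0,\qquad V_0=\varrho^{\delta-3}|x|^2x .
\]
The matrix $\nabla V_0$ is symmetric, and $\nabla V_0\ge\delta|x|^2\varrho^{\delta-3}I$. Also $|\nabla V_0|\lesssim\jx^2\varrho^{\delta-3}$ and $|\nabla^2V_0|+|\partial_tV_0|\lesssim\jx\varrho^{\delta-3}$. Apply \eqref{W2} with $\omega=\langle x/R'\rangle^{-2}\jx^2\varrho^{\delta-3}$ and $\ell=\jx$. For $\eps\ll\delta$ we obtain
\[
\iint\beta(t/R')\,\omega|\nabla\xi|^2\lesssim\int_\R(R^4+t^2)^{\frac{\delta-3}4}dt+\mathrm I+\mathrm{II},
\]
where the last two terms come from differentiating the cut-offs:
\[
\mathrm I=\int_{|t|\le2R'}\int\omega\,\frac{|x|^2}{R'^2+|x|^2}\,|\nabla\xi|^2,\qquad
\mathrm{II}=\frac1{R'}\int_{R'\le|t|\le2R'}\int\jx\,\omega\,|\xi||\nabla\xi| .
\]
By \eqref{NR}, the integral of $|\nabla\xi|^2$ over $\{|t|\le2R',\ \jx\sim r\}$ is $O((R'+r)r^{-\gamma})$. Summing over dyadic $r$,
\[
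\mathrm I\lesssim\sum_rr^{\delta-\gamma}\min(1,r/R')\lesssim R'^{\,\delta-\gamma},\qquad
\mathrm{II}\lesssim\sum_rr^{\delta-\gamma/2}\min(1,r^2/R')\lesssim R'^{\,-\gamma/8}.
\]
Letting $R'\to\infty$ gives $\iint\jx^2\varrho^{\delta-3}|\nabla\xi|^2\lesssim R^{\delta-1}$. Since $\varrho\sim R$ on $\cB_R$, the claim follows.
\end{proof}

\subsection{Localisation and non-resonant terms}

We return to the moving frame. By a \emph{cut-off} we mean a bounded function $m=m_1(t)m_2(|x|)$ supported in $\cB_{6R}$, with $m_2=1$ on $[0,R]$, $|\nabla m|\lesssim R^{-1}$ and $|\partial_tm|+|\nabla^2m|\lesssim R^{-2}$. Errors of size $e^{-cR}$ are $O(W^2)$, and we discard them.

For $\zeta=m\xi$ we have
\begin{equation}\label{n}
n:=(\cL-i\partial_t)\zeta=-m\cN-n',\qquad n'=(i\partial_tm+\Delta m)\xi+2\nabla m\cdot\nabla\xi .
\end{equation}
The definition of $W$ gives $\|n'\|_{L^2_{t,x}}\lesssim R^{-1}W$, and hence $\|n'\|_{L^{4/3}_{t,x}}\lesssim W$.

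In the next bounds, time is restricted to $|t|\le(8R)^2$. Clearly $\|\sfc\|_{L^4_t}\lesssim Y$. From $|\nabla\xi|\lesssim|\nabla\tilde\xi|+|\sfc|\jx^{-2}$ we get $\|\sy^2+\sy\sh\|_{L^2(\cB_{7R})}\lesssim Y^2+\eps X$. Use Lemma \ref{lem:b}, together with $\cD_2\zeta=-\frac i2m|w|^2+\alpha\,\partial_-m$. This yields
\begin{equation}\label{B1}
\|v\|_{L^2(|t|\le(6R)^2)}+\|b\|_{L^2(\cB_{6R})}+\|n\|_{L^2_tH^{-1}}+\|\sd(\zeta)\|_{L^2_t}\lesssim Y^2+\eps X+W .
\end{equation}
Put $\tilde\zeta=\zeta-m_1\sfc\cdot E$, so that $[\zeta]\sim\|\tilde\zeta\|_\cX$. We have
\[
\nabla\tilde\zeta=m\nabla\tilde\xi+\xi\nabla m-m_1(1-m_2)\,\sfc\cdot\nabla E .
\]
The other two terms of the norm are treated in the same way, and we obtain
\begin{equation}\label{B2}
\|\tilde\zeta\|_{L^2_t\cX}\lesssim X+W .
\end{equation}

Let $\Pi=\mathbf 1_{(\frac9{10},\frac{11}{10})}(i\partial_t)$. By the M.~Riesz theorem, sharp projections to intervals of time frequencies are bounded on $L^4$. Apply \eqref{away} to the Fourier transform of $\zeta$ in time, with the convention $i\partial_t\mapsto\tau$. By \eqref{B1}-\eqref{B2},
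\begin{equation}\label{B3}
\|\Pi\zeta\|_{L^4_{t,x}}\lesssim Y,\qquad\|(1-\Pi)\zeta\|_{L^2_tH^1}\lesssim\nu^2,\qquad\|\nabla\zeta-\Pi(m_1\sfc)\cdot\nabla E\|_{L^2_{t,x}}\lesssim\nu^2 .
\end{equation}

\begin{definition}
A function $F$ on $\R^{1+2}$ is \emph{non-resonant} if $F=F'+F''$, where $\|F'\|_{L^2}\lesssim Y^2$, the time frequencies of $F'$ lie within $\frac15$ of $\{0,\pm2\}$, and $\|F''\|_{L^{4/3}}\lesssim Y\nu^2$.
\end{definition}

\begin{lemma}\label{lem:nonres}\leavevmode
\begin{enumerate}
\item Let $F$ be non-resonant. If $\|f\|_{L^4}\lesssim Y$ and $\|(1-\Pi)f\|_{L^2}\lesssim\nu^2$, then $|\iint Ff|+|\iint F\overline f|\lesssim Y^2\nu^2$.
\item Let $m_1=\beta(t/R^2)$. Up to errors of size $e^{-cR}$, the product of $m_1$ with any of
\[
\xi^2,\quad\xi\nabla\xi,\quad\xi^3,\quad b\xi,\quad b,\quad\nabla b,\quad\cN_0,\quad v\cdot(\text{a localised function})
\]
agrees on $\R\times B_{4R}$ with a non-resonant function. Conjugates and bounded coefficients independent of $t$ are allowed.
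\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $F'$ and its conjugate are orthogonal to $\Pi f$. Apply H\"older's inequality to $F'(1-\Pi)f$ and $F''f$.

(2) Replace each factor $\xi$ by a cut-off of $\xi$, unchanged on $\cB_{5R}$, and attach $m_1$ to an undifferentiated factor $\zeta_1$. Let $f$ be $\zeta_2$ or $\nabla\zeta_2$. By \eqref{B3}, $f=f'+f''$ with $f'=\Pi f'$, $\|f'\|_{L^4}\lesssim Y$ and $\|f''\|_{L^2}\lesssim\nu^2$. Then
\[
\zeta_1f=(\Pi\zeta_1)f'+\bigl((1-\Pi)\zeta_1\cdot f'+\zeta_1f''\bigr)
\]
is non-resonant. The product of $\zeta_1$ with any function of $L^2$-norm $O(\nu^2)$ is non-resonant with $F'=0$. By \eqref{B1}, this covers $\xi^3$, $b\xi$, and $v\xi$ times a localised function.

The class is preserved by $t$-independent operators which are bounded on $L^2$ and $L^{4/3}$, such as $\nabla^i\sL^{-1}\nabla^j$ for $i,j\le1$. The claims for $b$, $\nabla b$ and $v$ therefore follow from \eqref{b}-\eqref{v}, since sources outside $B_{5R}$ contribute exponentially small errors. The claim for $\cN_0$ follows from the others.
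\end{proof}

\subsection{The virial bound}

From now on $m_1=\beta(t/R^2)$, $m=m_1\beta(|x|/R)$ and $\zeta=m\xi$.

\begin{proof}[Proof of \eqref{vir}]
Apply \eqref{coercive} to the Fourier transform of $\zeta$ in time and integrate in $\tau$. With $\sK=\sK_{i\partial_t}$, Plancherel's theorem and \eqref{B1} give
\begin{equation}\label{start}
cX(R)^2\le\int\cQ(\zeta)\,dt+\int\langle n,\sK\zeta\rangle\,dt+C(Y^4+\eps^2X^2+W^2).
\end{equation}

\emph{The first term.} Use Lemma \ref{lem:virial} with $V=m_1^2\,\beta(|x|/2R)\,x$, and integrate over all time:
\[
0=\iint\partial_tV\cdot p+\int\langle\cL\xi,\Lambda_V\xi\rangle\,dt+\int\langle\cN_0+iv_+Z,\Lambda_V\xi\rangle\,dt+\int\langle iv\cdot\nabla\xi,\Lambda_V\xi\rangle\,dt .
\]
We estimate the four integrals in turn.
\begin{itemize}
\item The first is $O(W^2)$, since $|\partial_tV|\lesssim R^{-2}|x|$.
\item The second is $\int\cQ(\zeta)\,dt+O(W^2)$. Indeed, by \eqref{V1} the two densities agree for $|x|\le R$, and elsewhere both are $O(|\nabla\xi|^2+R^{-2}|\xi|^2)$.
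\item For the third, use \eqref{V2}. Integrate by parts in the term $b\nabla\alpha$, and move $\Lambda_V$ onto $Z$. Each resulting term pairs a non-resonant function with a cut-off of $\xi$. By Lemma \ref{lem:nonres} and \eqref{B3}, the total is $O(Y^2\nu^2)$.
\item By \eqref{V3}, the fourth is bounded by $\int_{\cB_{4R}}|v||\xi|(|\nabla\xi|+e^{-c|x|}|\xi|)$. Splitting $\nabla\xi=\nabla\tilde\xi+\sfc\cdot\nabla E$, this is $O(\nu^2(\eps X+Y^2))$.
\end{itemize}
Hence $\int\cQ(\zeta)\,dt\lesssim Y^2\nu^2+\eps\nu^4+W^2$.

\emph{The second term.} We have $\sK\zeta=\Pi\sK\zeta$ and $\|\sK\zeta\|_{L^4}\lesssim Y$. In \eqref{n}, the term $n'$ therefore contributes $O(YW)$. By Lemma \ref{lem:nonres}, the term $m(\cN_0+iv_+Z)$ contributes $O(Y^2\nu^2)$. For the remaining term we integrate by parts:
\[
|\langle imv\cdot\nabla\xi,\sK\zeta\rangle|\lesssim|v|\int|\zeta||\nabla\sK\zeta|+|\nabla m||\xi||\sK\zeta|\,dx .
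\]
By \eqref{B2} and the definition of $\sK$, we have $|\nabla\sK\zeta|\le f_1(t,x)+f_2(t)\jx^{-2}$ with $\|f_1\|_{L^2}\lesssim\nu^2$ and $\|f_2\|_{L^4}\lesssim Y$. Also $\|\zeta\|_{L^2_x}\lesssim\eps$ and $\|\nabla m\|_{L^2_x}\lesssim1$. So the time integral is $O(\nu^2(\eps\nu^2+Y^2))$. Inserting these bounds into \eqref{start} gives \eqref{vir}.
\end{proof}

\subsection{The Fermi golden rule}\label{sec:FGR}

Let $g$ be the smooth solution of $\sP g=g$ such that $e^{iN\theta}g$ is radial and $g=\overline z^N(1+O(r^2))$ at the origin. By Bessel asymptotics, $g$ and its derivatives are $O(\jx^{-1/2})$.

\begin{lemma}\label{lem:Gamma}
$\Gamma:=(\overline Qe_N^2,g)=4\pi Ne_N(0)>0$.
\end{lemma}

\begin{proof}
Let $f=Qz^{-2N}$. Away from the origin $D_+f=0$, so Lemma \ref{lem:lin}(1) gives
\[
(\sP-1)f=(2\mathring F-1)f=-\rho f=-\overline Qe_N^2 .
\]
Apply Green's identity on $\{|x|>r\}$. There is no contribution from infinity, and so
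\[
\Gamma=\lim_{r\to0}\int_{|x|=r}f\,\partial_r\overline g-\overline g\,\partial_rf .
\]
Since $f=e_N(0)z^{-N}(1+O(r^2))$, the limit is $4\pi Ne_N(0)$.
\end{proof}

\begin{proof}[Proof of \eqref{FGR}]
\emph{Step 1: reduction to $\sfc_N$.} Fix $t$, write $\tilde\zeta=(\tilde\zeta_1,\tilde\zeta_2)$, and note that $[\zeta]\lesssim\eps$. The function
\[
u:=\tilde\zeta_2+im_1\sfc_0=m\alpha-im_1\sfc_N\rho z^{-N}+im_1\sfc_0(1-\rho)
\]
satisfies $\|u\|_{L^{2,\infty}}\lesssim\eps$ and $\|\nabla u\|_{L^2}\lesssim[\zeta]$. The inequality $\|u\|_{L^4}^2\lesssim\|u\|_{L^{2,\infty}}\|\nabla u\|_{L^2}$ \cite{MRR} gives $\|u\|_{L^4}^4\lesssim\eps^2[\zeta]^2$. Moreover $\|\tilde\zeta_1\|_{L^4}\lesssim[\zeta]$ and $|m_1\sfc_0|\lesssim\|u\|_{L^4}+[\zeta]$. Now
\[
\zeta=m_1\sfc_NE_N+(\tilde\zeta_1,u)+m_1\sfc_0\bigl(E_0-(0,i)\bigr),
\]
where $E_N$ and $E_0-(0,i)$ lie in $L^4$. Therefore
\begin{equation}\label{Yc}
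Y(R)^4\lesssim\int m_1|\sfc_N|^4\,dt+\eps^2\nu^4 .
\end{equation}
If $\cJ=\emptyset$ we are done.

\emph{Step 2: the second harmonic.} For $1\ll r_0\ll R$, put
\[
g_0=\beta(|x|/r_0)g,\qquad\Xi=\cD^*(D_+^*g_0,0),\qquad J(t)=(\xi,\Xi)=(D_+\cD_1\tilde\xi,g_0).
\]
All norms in time are taken over $|t|\le2R^2$. We have $\|J\|_{L^2_t}\lesssim_{r_0}X$. Since $D_+\cD_1\cL=(\sP+1)D_+\cD_1$,
\[
(i\partial_t-2)J=\bigl(D_+\cD_1\tilde\xi,(\sP-1)g_0\bigr)+(\cN,\Xi).
\]
Here $D_+\cD_1\tilde\xi=D_+^2\tilde w-iQ\partial_+\tilde\alpha$ and $\|(\sP-1)g_0\|_{H^1}\lesssim r_0^{-1/2}$. So the first term has $L^2_t$-norm $O(r_0^{-1/2}X)$. The second term is
\[
(\cN,\Xi)=(-i\alpha w,\sH D_+^*g_0)+\bigl((i\overline\alpha\psi-bw,\ i\overline w\psi)+iv\cdot\nabla\xi,\ \Xi\bigr).
\]
Substitute $\xi=\sfc\cdot E+\tilde\xi$. Up to an error of $L^2_t$-norm $O_{r_0}(\eps\nu^2)$, we are left with a quadratic polynomial in $\sfc$ and $\overline\sfc$. The pair $\Xi$ has weight $-2N-2$, so only the monomial $\sfc_N^2$ survives, and it arises only from $-i\alpha w$. For $(w,\alpha)=E_N$,
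\[
-i\alpha w=-\overline Qe_ND_-e_N=\tfrac12D_+^*(\overline Qe_N^2).
\]
So the coefficient of $\sfc_N^2$ is $\Gamma_0=\frac12(\overline Qe_N^2,\sP(\sP+1)g_0)$. By dominated convergence, $\Gamma_0\to\Gamma$ as $r_0\to\infty$. We have shown that
\[
\|(i\partial_t-2)J-\Gamma_0\sfc_N^2\|_{L^2_t}\le\bigl(Cr_0^{-1/2}+C_{r_0}\eps\bigr)\nu^2 .
\]

Also $(i\partial_t-1)\sfc_N=(\tilde\xi,(\cL-1)\varkappa_N)+(\cN,\varkappa_N)$ has $L^2_t$-norm $O(\nu^2)$. Integrate the identity
\[
i\partial_t(\overline\sfc_N^{\,2}J)=\overline\sfc_N^{\,2}\,(i\partial_t-2)J-2\,\overline\sfc_NJ\,\overline{(i\partial_t-1)\sfc_N}
\]
against $m_1$. Since $|\sfc_N|\lesssim\eps$, we obtain
\[
|\Gamma_0|\int m_1|\sfc_N|^4\,dt\le\bigl(Cr_0^{-1/2}+C_{r_0}(\eps+R^{-2})\bigr)\nu^4 .
\]
Choose $r_0$ large, and then $\eps$ and $R^{-1}$ small. The claim follows from Lemma \ref{lem:Gamma} and \eqref{Yc}.
\end{proof}

\section{Convergence to the vortex}\label{sec:end}

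\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\xi,b,q)$ be given by Proposition \ref{prop:gauge}.

\emph{Weak convergence.} Let $t_n\to\infty$. By \eqref{holder} and Lemma \ref{lem:b}, a subsequence of $(\xi,b,q)(t_n+\cdot)$ has a limit $(\xi_*,b_*,q_*)$ in the following sense. The pairs converge weakly in $H^1$ at each time, and strongly in $L^4_{\rm loc}$ locally uniformly in time. The functions $b$ converge weak-$*$ in $L^\infty_tL^2$. The centres converge locally uniformly, and their derivatives converge weak-$*$.

Each product in \eqref{constraint}-\eqref{eq} has at most one factor which converges only weakly. So the limit is a $C\eps$-perturbation on $\R$. By \eqref{flux} and lower semicontinuity it satisfies \eqref{NR}. Theorem \ref{thm:rigid} gives $\xi_*=0$. Hence $\xi(t)\rightharpoonup0$ in $H^1$ as $t\to\infty$. In particular,
\begin{equation}\label{pzero}
\int V\cdot p(t)\,dx\to0\quad\text{for every bounded $V$ which tends to zero at infinity}.
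\end{equation}

\emph{Convergence of the centre.} Consider case (I). For small $\delta>0$, the function $\Theta=\Theta_0+\delta x_j(1-\beta(|x|))$ is admissible. By \eqref{pzero}, for each fixed $R$,
\[
M_R^\Theta(t)-M_R^{\Theta_0}(t)=\delta\int p_j(t)\,dx+o(1).
\]
By \eqref{Mlimit}, the oscillation of $\int p_j\,dx$ at $t=\infty$ is $O(R^{-\gamma})$ for every $R$. So $\int p\,dx$ converges. By the conservation law in Proposition \ref{prop:gauge}, $q(t)$ converges to a limit $q_\infty$.

\emph{Local energy decay.} By \eqref{pzero} and \eqref{Mlimit} for $\Theta_0$, the quantity $\int\nabla\jx\cdot p\,dx$ converges. Test \eqref{law} against $\nabla\jx$ on $[t,t+1]$. We know that $\sy\to0$ locally uniformly, and the derivatives of $\nabla\jx$ decay. So Lemma \ref{lem:b} shows that the contributions of $T^\nl$, $S$ and $\cF$ tend to zero. Since $\nabla^2\jx\ge\jx^{-3}I$,
\[
\int_t^{t+1}\!\!\int\jx^{-3}|\nabla\xi|^2\to0 .
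\]

Finally, recentre at $q_\infty$ by applying the magnetic translation $\mathsf t_{q_\infty-q(t)}$ of Appendix \ref{app}. This moves the vortex by $O(|q_\infty-q(t)|)$ in $H^1$, so the three properties hold for $\mathsf u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Every self-dual $1$-vortex is a translate of $(\mathring A,Q)$ up to gauge. By Theorem \ref{thm:Z}(2), we may therefore assume that the data is $(\mathring A+a,Q+w)$ with $\|a\|_{H^1}+\|w\|_{L^2}\lesssim\eps_0^{1/2}$. The identity $D_+w=\psi+i\alpha Q+i\alpha w$ bounds $w$ first in $H^{1/2}\subset L^4$ and then in $H^1$, by $C\eps_0^{1/2}$. Now apply Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Construction of the gauge}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:gauge}]
\emph{Step 1: the solution lies in the affine space.} The gauge transformation which makes the data divergence-free has gradient in $H^1$. Apply Theorem \ref{thm:Z}(1) and undo this transformation. The solution is $k$-fold symmetric by uniqueness, and $A_t\in C_tL^2$. Also $\phi$ is bounded in $L^4+L^\infty$.

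By \eqref{SD}, the difference $(a',w')=(A,\phi)-(\mathring A,Q)$ is locally Lipschitz in time with values in $H^{-1}$. Since $\nabla a'\in C_tL^2$, we get $a'\in C_tH^1$. The identity $Dw'=\bfD\phi-DQ+ia'\phi$ shows that $w'$ is locally bounded in $H^1$, and so it is continuous in $L^4$. The same identity then gives $w'\in C_tH^1$.

\emph{Step 2: modulation.} Define the magnetic translation
\[
\mathsf t_q(A,\phi)=\bigl(A(\cdot+q)-d\chi_q,\ e^{-i\chi_q}\phi(\cdot+q)\bigr),\qquad\chi_q(x)=\int_0^1q\cdot\mathring A(x+sq)\,ds .
\]
It changes the vortex by a localised pair, equal to $q_+Z+O(|q|^2)$. A gauge transformation $\chi\in H^2$ changes it, to first order, by $\cD^*(0,-\chi)$.

Let $\xi$ be the perturbation obtained from a configuration by applying $\mathsf t_q$ and then $\chi$. Written in the original frame, the conditions $\Re\cD_2\xi=0$ and $(\xi,Z)=0$ depend smoothly on $(q,\chi)$ and on the configuration. At the vortex, their differential in $(q,\chi)$ is
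\[
(q,\chi)\mapsto\bigl(-\sL\chi,\ \|Z\|_{L^2}^2q_+\bigr).
\]
This is an isomorphism from $\R^2\times H^2$ to $L^2\times\C$. So the implicit function theorem gives a unique small solution $(q,\chi)$, continuous in time. The differential is also an isomorphism from $\R^2\times L^2$ to $H^{-2}\times\C$. Applying this to differences in time shows that $(q,\chi)$ is locally Lipschitz into $\R^2\times L^2$. By uniqueness, $\chi$ preserves the symmetry, and $q=0$ in case (II). The construction can be restarted as long as $\xi$ remains small.

\emph{Step 3: the equation.} In the moving frame, $\bfD_t$ is replaced by $\bfD_t+v\cdot\bfD$, and $F_{tj}$ by $F_{tj}+v^lF_{lj}$. Write the time component of the new connection as $b+v\cdot a$. Since $\mathring A(x+q)-\nabla_q\chi_q(x)$ is localised, $b\in L^\infty_{\rm loc}L^2$. Then \eqref{SD} reads
\begin{align*}
i\partial_tw&=-(D_--i\overline\alpha)\psi-b(Q+w)+iv\cdot D(Q+w),\\
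\partial_t\alpha&=(\overline Q+\overline w)\psi+\partial_+b+v\cdot\nabla\alpha+i\mathring Fv_+ .
\end{align*}
This is \eqref{eq}. By Lemma \ref{lem:lin}(4), $\|\xi\|_{H^1}\lesssim\|\psi\|_{L^2}+\|\xi\|_{H^1}^2$. The quantity $\|\psi\|_{L^2}\lesssim\eps$ is conserved. By continuity, the construction is global and $\|\xi\|_{H^1}\lesssim\eps$.

\emph{Step 4: conservation of momentum.} Consider case (I), and let $V$ be a constant vector. Lemma \ref{lem:virial} does not use the bound $|q|\le1$, so we may apply it. The pair $\sT_V$ generates a translation combined with a gauge transformation. So it preserves $\|\psi\|_{L^2}$ and the condition $\mathsf G=0$. By \eqref{ham}, $\langle\cL\xi+\cN_0,\sT_V\rangle=0$. Also $\langle i\partial_t\xi,V_+Z\rangle=0$. Hence
\[
\frac d{dt}\int V\cdot p\,dx=\langle i\sT_v,\sT_V\rangle=(v\wedge V)\Bigl(\|Z\|_{L^2}^2+\langle Z,\nabla_-\xi\rangle+\tfrac12\int\mathring F|w|^2\,dx\Bigr).
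\]
From $\sP Q=2\mathring FQ$ and Gauss's law,
\[
\langle Z,\nabla_-\xi\rangle=\int\mathring F\,\Im\cD_2\xi\,dx=-\tfrac12\int\mathring F|w|^2\,dx,\qquad\|Z\|_{L^2}^2=\int\mathring F\bigl(\tfrac12\rho+\mathring F\bigr)dx=\pi .
\]
Thus $\frac d{dt}\int p_+\,dx=i\pi v_+$. Since $|q(0)|\lesssim\eps$ and $\int|p|\,dx\lesssim\eps^2$, we conclude that $|q|\lesssim\eps$.
\end{proof}

\end{document}
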